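\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{A Characterization of Measures with Fourier Frames,\\ with Applications to Hypersurfaces and Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the finite Borel measures on $\R^d$ that admit a Fourier frame. Fu, Song and Wang excluded frames for certain Bernoulli convolutions by comparing the Fourier transforms of Walsh functions with that of the measure. We state this comparison for an arbitrary measure, as a pointwise inequality between Fourier transforms, and prove that it is the only obstruction to a frame. It follows that every set of finite $k$-dimensional area inside countably many $k$-planes has a Fourier frame, and that no smooth closed hypersurface has one, whatever its curvature. We also classify the compact real-analytic curves with Fourier frames. A closed one has a frame exactly when it does not lie in a plane.
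\end{abstract}

\section{Introduction}

Let $\mu$ be a nonzero finite positive Borel measure on $\R^d$, and write $e_\xi(x)=e^{2\pi i\xi\cdot x}$. We say that $\mu$ admits a \emph{Fourier frame} if there are a countable set $\Lambda\subset\R^d$ and constants $0<A\le B<\infty$ with
\[
 A\|f\|^2\le\sum_{\lambda\in\Lambda}|\ip f{e_\lambda}|^2\le B\|f\|^2,\qquad f\in L^2(\mu).
\]
The basic problem of the subject, stated for instance by Lev \cite[\S1.1]{Lev}, is to determine which measures have this property. Such a measure is of pure type, and the discrete and absolutely continuous cases are understood \cite{HLL,Lai,DL,NOU}. For singular continuous measures there are constructions and obstructions for particular families, but to our knowledge no necessary and sufficient condition. The two standard test cases have no frame: the sphere, by Iosevich, Lai, Liu and Wyman \cite{ILLW}, and the middle-third Cantor measure, by de Dios Pont, Liehr and Taylor \cite{PLT} and independently by Fu, Song and Wang \cite{FSW}.

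In this paper we show that the mechanism of \cite{FSW}, suitably formulated, accounts for \emph{every} measure without a Fourier frame. A \emph{packet} is a finite or infinite sequence $F=(f_i)$ in $L^2(\mu)$ with $\|F\|^2:=\sum_i\|f_i\|^2<\infty$. Its \emph{energy} is the function
\[
 E_F(\xi)=\sum_i|\ip{f_i}{e_\xi}|^2=\sum_i|\widehat{f_i\mu}(\xi)|^2 .
\]
For $\eps>0$, an \emph{$\eps$-obstruction} consists of packets $H$ and $F_n,G_n$ $(n\ge1)$ such that $\|F_n\|=1$, $\|G_n\|^2\le\eps$, and
\begin{equation}\label{eq:obs}
 \lim_{n\to\infty}E_{F_n}(\xi)=0,\qquad E_{F_n}(\xi)\le E_H(\xi)+E_{G_n}(\xi)\qquad\text{for all }\xi\in\R^d .
\end{equation}
No set of frequencies appears in this definition. Put $\Phi_\mu=|\widehat\mu|^2*e^{-\pi|\cdot|^2}$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every nonzero finite positive Borel measure $\mu$ on $\R^d$, the following are equivalent.
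\begin{enumerate}[label=(\roman*)]
\item $\mu$ admits no Fourier frame.
\item For every $\eps>0$ there is an $\eps$-obstruction.
\item For every $\eps>0$ there is an $\eps$-obstruction in which $E_H$ is a constant multiple of $\Phi_\mu$.
\end{enumerate}
\end{theorem}

\begin{remark}[Relation to the Walsh--quotient obstruction]
The implication (ii)$\Rightarrow$(i) is the idea of \cite{FSW}. There the Walsh function $W_{\{s\}}$ has energy $|\widehat\mu|^2u_s^2$, and the tangent quotients $u_s$ satisfy $u_s^2\le R^2+(cR)^{-2}u_{s-m}^2u_s^2$ for large $R$. This is \eqref{eq:obs} with $F_s=W_{\{s\}}$, $G_s=(cR)^{-1}W_{\{s-m,s\}}$ and $H$ the constant $R$. The proof in \cite{PLT} has the same form with $G_s=0$, and Fu and Wang \cite{FW} give an abstract version for frame measures. What is new in Theorem~\ref{thm:main} is the converse.
\end{remark}

The criterion is effective in both directions. We apply it to surface measures. Lev showed that compact pieces of smooth graphs admit frames, and asked what happens without the graph assumption \cite[Theorem 4.1 and \S5.3]{Lev}. Our first application produces frames without exhibiting any frequencies.

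\begin{theorem}\label{thm:flat}
Let $1\le k<d$, and let $Y\subset\R^d$ be a Borel set of finite positive $k$-dimensional area that is contained in a countable union of affine $k$-planes. Then the area measure on $Y$ admits a Fourier frame.
\end{theorem}

\begin{theorem}\label{thm:hyper}
Let $\Sigma\subset\R^d$, $d\ge2$, be a compact embedded $C^\infty$ hypersurface, possibly with smooth boundary. Let $N\subset S^{d-1}$ be the set of its unit normals, taken with both signs. If the interior of $N$ contains a great circle, then the surface measure of $\Sigma$ admits no Fourier frame. In particular, no closed $C^\infty$ hypersurface admits a Fourier frame.
\end{theorem}

In higher codimension the obstruction can disappear. For analytic curves we obtain a complete geometric answer.

\begin{theorem}\label{thm:curve}
Let $\gamma\subset\R^d$, $d\ge2$, be a compact, regular, embedded real-analytic arc or closed curve. Arc length on $\gamma$ fails to admit a Fourier frame if and only if $\gamma$ lies in a plane and every line of that plane is parallel to a tangent of $\gamma$.
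\end{theorem}

\begin{corollary}
A closed real-analytic curve admits a Fourier frame if and only if it is not planar. For example, $(\cos t,\sin t,a\sin2t)$ admits one if and only if $a\neq0$.
\end{corollary}

The closest earlier results are as follows. In \cite{ILLW} frames are constructed for boundaries of polytopes, which have finitely many facets. The case $k=d$ of Theorem~\ref{thm:flat} is the theorem of Nitzan, Olevskii and Ulanovskii \cite{NOU}. Nonexistence was proved in \cite{ILLW} for smooth convex surfaces of positive curvature. Chen and Liu \cite{CL} extended it to closed hypersurfaces of nonvanishing Gaussian curvature, and to the hemisphere, answering a question from \cite{KL}. Recently Fan and Liu \cite{FL} treated, among other cases, spherical zones $\{0<x_d<\delta\}$ and closed convex surfaces of finite type with at most one vanishing principal curvature at each point. Theorem~\ref{thm:hyper} needs no convexity, curvature or finite-type hypothesis. We know of no earlier example of a smooth closed curve with a Fourier frame. Obstructions for other classes of measures appear in \cite{LL,WT}.

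We now outline the proof of Theorem~\ref{thm:main}. If there is no $\eps$-obstruction, a separation argument gives finite weighted systems of exponentials with a fixed upper bound that detect a long range of basis vectors and almost ignore the first few. Passing to a limit does not give a frame, because the frequencies may escape to infinity. It gives only an operator that is bounded below on a subspace of finite codimension. We take a sequence of such operators and replace each by a finite system on a finite range, chosen so that the next operator has already taken over where the range ends. The sum of these finite systems is a weighted frame up to finitely many dimensions, and a theorem of Freeman and Speegle removes the weights.

Section~\ref{sec:pre} fixes notation and records two lemmas. Section~\ref{sec:dual} proves Theorem~\ref{thm:main}. Section~\ref{sec:surf} derives Theorems~\ref{thm:flat} and~\ref{thm:hyper}, and Section~\ref{sec:curve} proves Theorem~\ref{thm:curve}. Section~\ref{sec:scope} discusses the limits of the results.

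\section{Preliminaries}\label{sec:pre}

The space $L^2(\mu)$ is separable, and the exponentials span a dense subspace by uniqueness of the Fourier transform. We write $f\otimes f$ for the operator $h\mapsto\ip hf f$. A packet $F$ defines a positive trace-class operator $\rho_F=\sum_if_i\otimes f_i$, with
\[
 E_F(\xi)=\ip{\rho_Fe_\xi}{e_\xi},\qquad \|F\|^2=\tr\rho_F .
\]
By the spectral theorem, every positive trace-class operator arises in this way from a packet with entries in its range. In particular, for $\chi\in L^2(\mu)$ and $0\le p\in L^1(\R^d)$, the operator $\int(\chi e_\zeta)\otimes(\chi e_\zeta)\,p(\zeta)\,d\zeta$ gives a packet $F$ with
\begin{equation}\label{eq:avg}
 E_F=|\widehat{\chi\mu}|^2*p,\qquad \|F\|^2=\|\chi\|^2\int p .
\end{equation}
Thus $\Phi_\mu$ is an energy. Concatenating packets adds their energies and their squared norms.

\begin{lemma}\label{lem:dct}
Let $a_n,b_n,h$ be nonnegative measurable functions on a measure space. Suppose that $h$ is integrable, $a_n\to0$ pointwise and $a_n\le h+b_n$. Then $\limsup\int a_n\le\limsup\int b_n$.
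\end{lemma}
\begin{proof}
We have $a_n\le\min(a_n,h)+b_n$, and $\int\min(a_n,h)\to0$ by dominated convergence.
\end{proof}

We shall use the discretization theorem of Freeman and Speegle \cite{FS}, which rests on \cite{MSS}. Let $\nu$ be a $\sigma$-finite measure on a space whose singletons are measurable, and let $\Psi$ be a bounded measurable map from that space to a separable Hilbert space. If $\int|\ip f{\Psi}|^2d\nu$ is comparable to $\|f\|^2$ for all $f$, then some sequence $(\Psi(\xi_j))_j$ is a frame.

\begin{lemma}\label{lem:disc}
Let $\nu$ be a positive Borel measure on $\R^d$ and let $A,B>0$. Suppose that $\int|\ip f{e_\xi}|^2d\nu(\xi)$ is at most $B\|f\|^2$ for all $f\in L^2(\mu)$, and at least $A\|f\|^2$ for all $f$ in a closed subspace of finite codimension. Then $\mu$ admits a Fourier frame.
\end{lemma}
\begin{proof}
Testing the upper bound on exponentials shows that $\nu$ is locally finite. The bounded operator $f\mapsto\widehat{f\mu}$ from $L^2(\mu)$ to $L^2(\nu)$ has finite-dimensional kernel. Since the exponentials are complete, adding finitely many point masses to $\nu$ makes it injective. It is still bounded below on a subspace of finite codimension, so its range is closed, and hence it is bounded below. The Freeman--Speegle theorem gives a frame $(e_{\xi_j})_j$. By its upper bound, each frequency is repeated a bounded number of times, so we may delete the repetitions.
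\end{proof}

\section{Abstract gluing and duality}\label{sec:dual}

In the next two propositions $L^2(\mu)$ is infinite-dimensional. The positive trace-class operator
\[
 \rho_0=\int e_\zeta\otimes e_\zeta\,e^{-\pi|\zeta|^2}d\zeta
\]
is injective, and $\ip{\rho_0e_\xi}{e_\xi}=\Phi_\mu(\xi)$. Fix an orthonormal basis of eigenvectors of $\rho_0$, with eigenvalues $\lambda_1\ge\lambda_2\ge\dots>0$. Let $P_n$ be the projection onto the first $n$ of them, and put $Q_n=I-P_n$. Let $\mathcal C$ be the convex cone of finite sums $\sum_jw_j\,e_{\xi_j}\otimes e_{\xi_j}$ with $w_j\ge0$, and put $\mathcal C_K=\{S\in\mathcal C:\|S\|\le K\}$.

\begin{proposition}\label{prop:glue}
Let $K>0$. Suppose that for all $m\ge1$ and $\delta>0$ there are an integer $n$ and an operator $T$ in the strong closure of $\mathcal C_K$ such that
\begin{equation}\label{eq:T}
 \|TP_m\|\le\delta,\qquad Q_nTQ_n\ge Q_n .
\end{equation}
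Then $\mu$ admits a Fourier frame.
\end{proposition}
\begin{proof}
We use the standard construction of quasicentral approximate units \cite{Arv}. Given bounded operators $T,T'$, an integer $a$ and $\delta>0$, there is a finite convex combination $X$ of the projections $P_j$, $j\ge a$, with $\|[X,T]\|\le\delta$ and $\|[X,T']\|\le\delta$. Indeed, the commutators $[P_j,T]$ and $[P_j,T']$ are compact, uniformly bounded, and tend to zero strongly. So they tend to zero weakly in the Banach space of compact operators, and Mazur's lemma applies to the pairs.

Put $\delta_k=2^{-k}/24$. We construct integers $m_1<m_2<\cdots$. As soon as $m_k$ is chosen, we fix $T_k$ and $n_k$ satisfying \eqref{eq:T} with $m=m_k$ and $\delta=\delta_k$. We also construct operators $S_k\in\mathcal C_K$, and convex combinations $X_k$ of the $P_j$ with $a_k\le j\le b_k$. Start with $m_1=1$, $m_2=2$, and with $X_1$ such that $a_1\ge n_1$ and $\|[X_1,T_1]\|\le\delta_1$. At step $k\ge1$ the operators $T_k,T_{k+1},X_k$ are known, and we make three choices in order.
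\begin{enumerate}[label=(\alph*)]
\item Choose $X_{k+1}$ with $a_{k+1}>\max(b_k,n_{k+1})$ whose commutators with $T_k$ and $T_{k+1}$ have norm at most $\delta_{k+1}$. Put $D_k=X_{k+1}-X_k$.
\item Choose $S_k\in\mathcal C_K$ with $\|(S_k-T_k)D_k\|\le\delta_k$ and $\|S_kP_{m_k}\|\le2\delta_k$. This is possible because $D_k$ and $P_{m_k}$ have finite rank.
\item Choose $m_{k+2}>m_{k+1}$ with $\|S_kQ_{m_{k+2}}\|\le\delta_k$. This is possible because $S_k$ has finite rank.
\end{enumerate}

For the upper bound, put $\Pi_k=P_{m_{k+2}}-P_{m_k}$. Then $\|S_k(I-\Pi_k)\|\le3\delta_k$, so $\|S_k-\Pi_kS_k\Pi_k\|\le6\delta_k$ and $S_k\le K\Pi_k+6\delta_kI$. Since $\sum_k\Pi_k\le2I$, we get
\[
 \sum_kS_k\le(2K+\tfrac14)I .
\]

For the lower bound, note that $D_k$ is diagonal in our basis, $0\le D_k\le I$, and its nonzero entries have indices in $(a_k,b_{k+1}]$. As $a_k\ge n_k$, we have $D_kT_kD_k\ge D_k^2$. Also $\|[T_k,D_k]\|\le2\delta_k$, so (b) gives $\|S_kD_k^2-D_kT_kD_k\|\le3\delta_k$. Therefore
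\[
 S_kD_k^2+D_k^2S_k\ge2D_k^2-6\delta_kI,\qquad D_k^2S_kD_k^2\le KD_k^2 .
\]
Expanding the inequality $(I-K^{-1}D_k^2)S_k(I-K^{-1}D_k^2)\ge0$ now gives
\[
 S_k\ge K^{-1}(D_k^2-6\delta_kI).
\]
At each index larger than $b_1$, the entries of the $D_k$ sum to one and at most two of them are nonzero. Hence $\sum_kD_k^2\ge\frac12Q_{b_1}$, and
\[
 \sum_k\ip{S_kf}f\ge\frac1{4K}\|f\|^2\qquad\text{whenever }f=Q_{b_1}f .
\]
Finally, $\sum_k\ip{S_kf}f=\int|\ip f{e_\xi}|^2d\nu$ for a purely atomic measure $\nu$. Lemma~\ref{lem:disc} completes the proof.
\end{proof}

The next proposition obtains the hypothesis \eqref{eq:T} from the absence of an obstruction.

\begin{proposition}\label{prop:dual}
Suppose that, for some $\eps>0$, there is no $\eps$-obstruction in which $E_H$ is a multiple of $\Phi_\mu$. Then the hypothesis of Proposition~\ref{prop:glue} holds with $K=1/\eps$.
\end{proposition}
\begin{proof}
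Fix $m$ and $\delta$, and put $M=K/(\lambda_m\delta^2)$. A packet $F$ of norm one with entries in the range of $Q_n$ satisfies $E_F(\xi)\le\|Q_ne_\xi\|^2$, which tends to zero as $n\to\infty$. By hypothesis, there is therefore an $n$ for which no such packet satisfies
\begin{equation}\label{eq:forbid}
 E_F\le M\Phi_\mu+E_G\quad\text{with }\|G\|^2\le\eps .
\end{equation}

Fix $j>n$ and put $\Pi=P_j-P_n$. Consider the real Banach space of triples $(X,Y,t)$, where $X$ is a self-adjoint operator on the range of $\Pi$, $Y$ is a compact self-adjoint operator on $L^2(\mu)$, and $t\in\R$. It contains the convex cone and the open convex set
\begin{align*}
 \mathcal A&=\{(\Pi S\Pi,\ S,\ \tr(S\rho_0)):S\in\mathcal C\},\\
 \mathcal U&=\{(X,Y,t):\min\operatorname{spec}X>1,\ \max\operatorname{spec}Y<K,\ t<1/M\}.
\end{align*}
We claim that they meet. Otherwise the Hahn--Banach theorem gives a functional
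\[
 L(X,Y,t)=\tr(\rho X)-\tr(\rho'Y)-\beta t
\]
with $L\le0$ on $\mathcal A$ and $L>0$ on $\mathcal U$. Here $\rho$ is self-adjoint on the range of $\Pi$, and $\rho'$ is self-adjoint and of trace class. The set $\mathcal U$ is stable under increasing $X$ and decreasing $Y$ or $t$, so $\rho\ge0$, $\rho'\ge0$ and $\beta\ge0$. Taking the infimum of $L$ over $\mathcal U$ gives
\[
 \tr\rho\ge K\tr\rho'+\beta/M .
\]
As $L\ne0$, we have $\rho\ne0$ and may assume $\tr\rho=1$. Then $\tr\rho'\le\eps$ and $\beta\le M$. For $S=e_\xi\otimes e_\xi$, the inequality $L\le0$ reads
\[
 \ip{\rho e_\xi}{e_\xi}\le\beta\Phi_\mu(\xi)+\ip{\rho'e_\xi}{e_\xi},
\]
where $\rho$ is extended by zero. This is an instance of \eqref{eq:forbid}, so the claim holds.

Thus for every $j>n$ there is $S_j\in\mathcal C_K$ such that $\tr(S_j\rho_0)\le1/M$, and $\ip{S_jf}f\ge\|f\|^2$ on the range of $P_j-P_n$. Since $\rho_0\ge\lambda_mP_m$, we have $\|P_mS_jP_m\|\le1/(M\lambda_m)=\delta^2/K$. Let $T$ be a weak operator limit of a subsequence of $(S_j)$. Then $Q_nTQ_n\ge Q_n$, and $\|TP_m\|^2\le K\|P_mTP_m\|\le\delta^2$. The set $\mathcal C_K$ is convex, so its weak and strong operator closures agree, and $T$ lies in the latter.
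\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Clearly (iii) implies (ii). If $\Lambda$ gives a frame with bounds $A,B$ and an $\eps$-obstruction exists, then Lemma~\ref{lem:dct}, applied to \eqref{eq:obs} with counting measure on $\Lambda$, gives $A\le B\eps$. So (ii) implies (i). Finally, suppose that (iii) fails. If $L^2(\mu)$ is finite-dimensional, a finite spanning set of exponentials is a frame. Otherwise Propositions~\ref{prop:dual} and~\ref{prop:glue} give a frame. So (i) fails.
\end{proof}

\section{Flat pieces and smooth hypersurfaces}\label{sec:surf}

A pointwise inequality survives averaging over unbounded sets of frequencies. This makes Theorem~\ref{thm:main} convenient for proving existence.

\begin{proof}[\bf Proof of Theorem~\ref{thm:flat}]
Let $\mu$ be the area measure on $Y$, and let $Y_1,Y_2,\dots$ be distinct $k$-planes covering $Y$. Their pairwise intersections are $\mu$-null, and so is every other $k$-plane. Let $V$ range over the countably many $k$-dimensional linear subspaces parallel to some $Y_j$.

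For a packet $F=(f_i)$ and $\zeta\in V$, let $A_F(V,\zeta)$ be the limit, as $r\to\infty$, of the average of $E_F(\zeta+\eta)$ over $\{\eta\in V^\perp:|\eta|\le r\}$. Apply Wiener's lemma to the projection of the measure $f_i\overline{e_\zeta}\mu$ on $V^\perp$. Since the series defining $E_F$ converges uniformly, the limit exists and equals
\[
 A_F(V,\zeta)=\sum_{j:\,Y_j\parallel V}\ \sum_i|\ip{f_i}{e_\zeta\mathbf 1_{Y_j}}|^2 .
\]
By Plancherel's theorem, $\sum_V\int_VA_F(V,\zeta)\,d\zeta=\|F\|^2$.

Suppose that an $\eps$-obstruction is given. Averaging \eqref{eq:obs} gives $A_{F_n}\le A_H+A_{G_n}$. The quantity $\ip{\rho_{F_n}h}h$ is at most $\|h\|^2$ and tends to zero when $h$ is an exponential. By density it tends to zero for every $h\in L^2(\mu)$. Since $\sum_j\mu(Y_j)<\infty$, it follows that $A_{F_n}\to0$ pointwise. Lemma~\ref{lem:dct} gives $1\le\eps$. Hence condition (ii) of Theorem~\ref{thm:main} fails, and $\mu$ admits a Fourier frame.
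\end{proof}

We turn to Theorem~\ref{thm:hyper}. As in \cite{ILLW,CL}, modulated bump functions serve as test functions, and stationary phase gives lower bounds in nondegenerate normal directions. We need no lower bound for a fixed function in the degenerate directions. They are absorbed by the small packet $G_n$, which plays the part of the two-coordinate Walsh function in \cite{FSW}.

\begin{proof}[\bf Proof of Theorem~\ref{thm:hyper}]
Let $\sigma$ be the surface measure and $k=d-1$. Let $N'$ be the set of unit normals at interior points of nonzero Gaussian curvature. It is open. The set $Z=N\setminus N'$ is compact. It consists of critical values of the Gauss map and of normals at boundary points, so it is null in $S^{d-1}$ by Sard's theorem.

After a small rotation, the given great circle still lies in the interior of $N$ and passes through some $n_0\in N'$. Let $\tau$ be a point of this circle orthogonal to $n_0$. Fix $0<\beta<1/100$ so small that
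\begin{align*}
 W&=\{\omega\in S^{d-1}:\dist(\omega,\R n_0+\R\tau)\le10\beta\}\subset N,\\
 W_0&=\{\omega\in S^{d-1}:\dist(\omega,\R n_0)\le10\beta\}\subset N'.
\end{align*}
Choose a smooth $\chi$ with $\|\chi\|=1$, supported in an interior patch where the curvature is nonzero and the normals are within $\beta/2$ of $\pm n_0$. Put $\Gamma=\{\eta:\dist(\eta,\R n_0)\le\beta|\eta|\}$. Stationary phase \cite[\S1.2]{Sogge} and integration by parts give
\[
 |\widehat{\chi\sigma}(\eta)|^2\le C(1+|\eta|)^{-k}\quad(\eta\in\R^d),\qquad
 |\widehat{\chi\sigma}(\eta)|^2\le C(1+|\eta|)^{-d-1}\quad(\eta\notin\Gamma).
\]
For a large integer $R$, formula \eqref{eq:avg} gives a packet $F_R$ of norm one whose energy at $\xi$ is the average of $|\widehat{\chi\sigma}(\xi-\zeta)|^2$ over $\zeta\in B(R\tau,\beta R)$. Considering $|\xi|\le4R$ and $|\xi|>4R$ separately, and using $k<d$, we obtain
\begin{equation}\label{eq:FR}
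 E_{F_R}(\xi)\le C_0(R+|\xi|)^{-k}.
\end{equation}
In particular $E_{F_R}\to0$ pointwise.

Put $\Omega_R=\Gamma+B(R\tau,2\beta R)$. Every $\xi\in\Omega_R$ lies within $3\beta(t^2+R^2)^{1/2}$ of $tn_0+R\tau$ for some $t\in\R$. Thus $|\xi|\ge\frac12(t^2+R^2)^{1/2}$, and for $\xi\in\Omega_R$ we have
\begin{equation}\label{eq:Omega}
 |\xi|\ge R/2,\qquad \xi/|\xi|\in W,\qquad\text{and}\quad \xi/|\xi|\in W_0\ \text{ if }|\xi|\ge R/\beta .
\end{equation}
Given $\eps>0$, cover $Z$ by finitely many open caps $U_i$ that miss $W_0$, with centres $\omega_i\in Z$ and radii $\theta_i$ satisfying $\sum_i\theta_i^k\le\eps$. We dominate $E_{F_R}$ on three regions.

First let $\xi\notin\Omega_R$. For $\zeta\in B(R\tau,\beta R)$ we have $\xi-\zeta\notin\Gamma$ and $|\xi-\zeta|\ge\beta R$, hence $|\xi-\zeta|\ge c|\xi|$. So $E_{F_R}(\xi)\le C(1+|\xi|)^{-d-1}$. This is at most a constant multiple of $|\widehat\sigma|^2*(1+|\cdot|)^{-d-1}$, which by \eqref{eq:avg} is the energy of a fixed packet $H_1$.

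Next let $\xi\in\Omega_R$ have direction in $W\setminus\bigcup_iU_i$, a compact subset of $N'$. Each $\omega\in N'$ is normal at an interior point of nonzero curvature. If $h$ is a bump function with small support that is nonzero at this point, stationary phase gives $|\widehat{h\sigma}(\xi)|^2\ge c|\xi|^{-k}$ for all large $\xi$ with direction near $\omega$. By compactness, \eqref{eq:FR} and \eqref{eq:Omega}, there is a finite packet $H_2$, independent of $R$, with $E_{F_R}\le E_{H_2}$ on this region for all large $R$.

Finally let $\xi\in\Omega_R$ have direction in $U_i$. Then $|\xi|\le R/\beta$ by \eqref{eq:Omega}. Choose $y_i\in\Sigma$ with normal $\omega_i$, and put $r_i=\beta/(100\theta_iR)$ and $B_i=\Sigma\cap B(y_i,r_i)$. For large $R$ we have $\sigma(B_i)\ge cr_i^k$, and
\[
 |\xi\cdot(x-y_i)|\le(R/\beta)(\theta_ir_i+Cr_i^2)\le\tfrac1{10},\qquad x\in B_i .
\]
So $g_i=2C_0^{1/2}R^{-k/2}\sigma(B_i)^{-1}\mathbf 1_{B_i}$ satisfies
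\[
 |\ip{g_i}{e_\xi}|^2\ge C_0R^{-k}\ge E_{F_R}(\xi),\qquad\|g_i\|^2\le C_1\theta_i^k,
\]
with $C_1$ independent of $\eps$ and $R$.

With $G_R=(g_i)_i$ and $H$ the concatenation of $H_1$ and $H_2$, the packets $F_R,G_R,H$ for large $R$ form a $C_1\eps$-obstruction. By Theorem~\ref{thm:main} there is no frame. If $\Sigma$ is closed, every linear function attains a maximum on it, so $N=S^{d-1}$.
\end{proof}

\section{Binormal frequencies and space curves}\label{sec:curve}

Theorem~\ref{thm:main} tells us to look for frequencies that detect oscillating functions much better than any fixed function. On a space curve these lie just off the binormal directions. We first reduce the construction to a statement about projections of measures.

Parametrize the curve by arc length, $\gamma:J\to\R^d$. For a closed curve put $J=\G=\R/L\Z$. For an arc put $J=[0,L]$ and $\G=\R$, and extend functions on $J$ by zero. In this section $c,C>0$ denote constants independent of the small parameter $\delta$, and $\asymp$ denotes comparability with such constants.

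\begin{proposition}\label{prop:symbol}
Let $\gamma$ be smooth and embedded, and let $0<\alpha\le1$. Suppose that for all small $\delta>0$ there is a positive measure $m_\delta$, supported in a fixed ball of $\R^d$, with the following property. For each $t\in J$, its image under $\xi\mapsto\xi\cdot\gamma'(t)$ has a density $p_t$, and
\begin{enumerate}[label=(P\arabic*)]
\item $p_t\le C$ for every $t$;
\item $p_t(\tau)\ge c$ for $\delta^3\le|\tau|\le\delta^2$ and every $t$;
\item $p_t(\tau)\le C\delta^\alpha$ for $|\tau|\le\delta^5$, unless $t$ lies in a set of measure at most $C\delta^\alpha$.
\end{enumerate}
Then arc length on $\gamma$ admits a Fourier frame.
\end{proposition}
\begin{proof}
Put $R=\delta^{-40}$, $\ell=\delta^{20}$ and $\kappa=\delta^5/2$. Let $w=m_\delta*\kappa^{-d}\psi(\cdot/\kappa)$, where $\psi$ is a fixed smooth probability density supported in the unit ball. By (P1) the mass of $m_\delta$ is bounded, so the inverse Fourier transform of $w$ satisfies
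\begin{equation}\label{eq:wdecay}
 |\check w(z)|+|\nabla\check w(z)|\le C(1+\kappa|z|)^{-3}.
\end{equation}
Let $J^*$ be the $\ell$-neighbourhood of $J$ in $\G$. For $x\in J^*$ let $v(x)$ be the value of $\gamma'$ at the nearest point of $J$, and let $a(x,\cdot)$ be the density of the image of $w\,d\xi$ under $\xi\mapsto\xi\cdot v(x)$. Then $0\le a\le C$, $a(x,\tau)=0$ for $|\tau|\ge C$, and $a(x,\tau)\ge c$ for $2\delta^3\le|\tau|\le\delta^2/2$. Moreover $a(x,\tau)\le C\delta^\alpha$ for $|\tau|\le\kappa$, unless $x$ lies in a set $J_0$ of measure at most $C\delta^\alpha$.

Put $d\nu_\delta=R^{1-d}w(\xi/R)\,d\xi$. On $L^2(J)$, the quadratic form $q_\delta(f)=\int|\ip f{e_\xi}|^2d\nu_\delta$ has kernel
\[
 K(t,s)=R\,\check w\bigl(R(\gamma(t)-\gamma(s))\bigr).
\]
We compare it with a standard windowed Fourier model. Fix a real $g\in C_c^\infty(-1,1)$ with $\|g\|_2=1$, and put $g_\ell=\ell^{-1/2}g(\cdot/\ell)$. For $f\in L^2(\G)$ define
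\[
 Vf(x,\tau)=\int f(x+u)g_\ell(u)e^{-2\pi i\tau u}du,\qquad
 q(f)=\int_{J^*}\!\int_\R a(x,\tau/R)\,|Vf(x,\tau)|^2\,d\tau\,dx .
\]
On $L^2(J)$ the form $q$ has kernel
\[
 K'(t,s)=\int g_\ell(t-x)g_\ell(s-x)\,R\,\check w\bigl(R(t-s)v(x)\bigr)\,dx,
\]
where differences in $\R/L\Z$ are represented by numbers of least modulus. Write $u=|t-s|$. We have $|\gamma(t)-\gamma(s)|\ge cu$, and $\int g_\ell(t-x)g_\ell(s-x)\,dx=1+O(u/\ell)$. On the support of the integrand, $|\gamma(t)-\gamma(s)-(t-s)v(x)|\le C\ell u$. So \eqref{eq:wdecay} gives
\[
 |K-K'|\le C(R/\ell+R^2\ell)\,u\,(1+\kappa Ru)^{-3},
\]
and Schur's test yields
\begin{equation}\label{eq:schur}
 |q_\delta(f)-q(f)|\le C\kappa^{-2}\bigl((R\ell)^{-1}+\ell\bigr)\|f\|^2\le C\delta^{10}\|f\|^2,\qquad f\in L^2(J).
\end{equation}

Let $\pi_f$ be $|\widehat f|^2$ times Plancherel measure on the dual group of $\G$, viewed as a measure on $\R$ of mass $\|f\|^2$. Then
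\[
 \int_\R|Vf|^2d\tau=\int|f(x+u)|^2g_\ell(u)^2du,\qquad
 \int_\G|Vf|^2dx=\int|\widehat{g_\ell}(\tau-\lambda)|^2d\pi_f(\lambda).
\]
By Chebyshev's inequality, the probability density $|\widehat{g_\ell}|^2$ has mass at most $C\delta^{20}$ outside $[-\delta^{-30},\delta^{-30}]$. For $f\in L^2(J)$ the function $Vf$ vanishes when $x\notin J^*$. The lower bound for $a$ and \eqref{eq:schur} therefore give
\begin{equation}\label{eq:low}
 q_\delta(f)\ge c\,\pi_f\{4\delta^{-37}\le|\lambda|\le\tfrac14\delta^{-38}\}-C\delta^{10}\|f\|^2 .
\end{equation}

For an upper bound, split $f=f_1+f_2+f_3$ according to the frequency ranges $|\lambda|<\delta^{-\alpha/2}$, $\delta^{-\alpha/2}\le|\lambda|\le\delta^{-41}$ and $|\lambda|>\delta^{-41}$. We have $q(f_2)\le C\|f_2\|^2$, and $q(f_3)\le C\delta^{20}\|f\|^2$ by the support of $a$. In $q(f_1)$, the region $|\tau|>\kappa R=\delta^{-35}/2$ contributes at most $C\delta^{20}\|f\|^2$. The region $|\tau|\le\kappa R$, $x\notin J_0$ contributes at most $C\delta^\alpha\|f\|^2$. The region $x\in J_0$ contributes at most $C\delta^\alpha\|f_1\|_\infty^2\le C\delta^{\alpha/2}\|f\|^2$. Since $q(f)\le3\sum_iq(f_i)$, we obtain
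\begin{equation}\label{eq:up}
 q_\delta(f)\le C\pi_f\{\delta^{-\alpha/2}\le|\lambda|\le\delta^{-41}\}+C\delta^{\alpha/2}\|f\|^2 .
\end{equation}

Let $\nu=\sum_{j\ge0}\nu_{\delta_j}$, where $\delta_{j+1}=\delta_j^{1.01}$ and $\delta_0$ is small. The ranges in \eqref{eq:up} have bounded overlap, so $\nu$ satisfies the upper bound of Lemma~\ref{lem:disc}. The ranges in \eqref{eq:low} cover $|\lambda|\ge4\delta_0^{-37}$, and the error terms there sum to at most $\frac c4\|f\|^2$. Restriction of $\widehat f$ to a bounded interval is a compact operator on $L^2(J)$. Hence $\pi_f\{|\lambda|\ge4\delta_0^{-37}\}\ge\frac12\|f\|^2$ on a closed subspace of finite codimension. On this subspace $\nu$ has lower bound $c/4$, and Lemma~\ref{lem:disc} applies.
\end{proof}

The measure built below is modelled on the classical density $(1-|\xi|^2)^{-1/2}$ on the disc, whose projections are constant by Archimedes' theorem. We use a thin boundary layer of such a density, placed along the curve dual to the tangent directions of $\gamma$.

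\begin{proposition}\label{prop:binormal}
If $\gamma$ is real-analytic and lies in no plane, then it satisfies the hypothesis of Proposition~\ref{prop:symbol} for some $\alpha>0$.
\end{proposition}
\begin{proof}
Fix $t_0\in J$ and a side of $t_0$ in $J$. We construct a measure satisfying (P1) and (P3) on all of $J$, and (P2) on a one-sided neighbourhood $J_1$ of $t_0$ that does not depend on $\delta$. By compactness, a finite sum of such measures proves the proposition. The exponent $\alpha>0$ may decrease from line to line.

The analytic functions $v\cdot\gamma'$, $v\in\R^d$, form a space of dimension at least three. So there are $v_1,v_2$ such that $z_1=v_1\cdot\gamma'$ and $z_2=v_2\cdot\gamma'$ vanish at $t_0$ to finite orders $1\le n_1<n_2$. Choose $v_0$ such that $z_0=v_0\cdot\gamma'$ is nonzero at each of the finitely many zeros of $z_1$. Then
\begin{equation}\label{eq:z}
 |z_0|+|z_1|\ge c\quad\text{on }J .
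\end{equation}
Put $x=z_1/z_0$ and $y=z_2/z_0$ wherever $z_0\ne0$. Change the signs of $v_1,v_2$ so that $x,y>0$ near $t_0$ on the chosen side. There $y=\phi(x)$, where $\phi$ is a convergent power series in $x^{1/n_1}$ whose leading term is a positive multiple of $x^{n_2/n_1}$. Put $\beta=n_2/n_1-2>-1$. Fix $x_1>0$ so small that the series converges beyond $3x_1$ and
\[
 \phi''(s)\asymp s^\beta\qquad(0<s\le3x_1).
\]
Let $J_1$ be the interval starting at $t_0$ on which $x$ runs from $0$ to $x_1$, and define $r>0$ by $r^{2+|\beta|}=\delta^{1/2}$.

\smallskip
\emph{The points of $J_1$ with $x\le r$.}
Let $m'$ be the image of Lebesgue measure on $[-2r,2r]\times[-1,1]$ under $(a,b)\mapsto av_0+bv_1$. Its projection along $\gamma'(t)$ has density at most $\min(2/|z_0|,4r/|z_1|)$. This gives (P1), by \eqref{eq:z}. It also gives (P3), because $\{|z_1|\le r^{1/2}\}$ has measure $O(\delta^\alpha)$. If $t\in J_1$ and $x\le r$, the density equals $2/|z_0|$ for $|\tau|\le r|z_0|$, which gives (P2) at these points.

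\smallskip
\emph{The points of $J_1$ with $x\ge r$.}
Let $m''$ be the image of the measure
\[
 \phi''(s)^{1/2}u^{-1/2}\,ds\,du\qquad\text{on }[r/2,2x_1]\times[\delta^4,\delta]
\]
under the bounded map $\xi(s,u)=v_2-\phi'(s)v_1+(u+s\phi'(s)-\phi(s))v_0$. Fix any $t\in J$. Then
\begin{equation}\label{eq:der}
 \partial_s\bigl(\xi(s,u)\cdot\gamma'(t)\bigr)=\phi''(s)(z_0s-z_1).
\end{equation}
Call $s\in[r/2,2x_1]$ \emph{near} if $|z_1|\le3x_1|z_0|$ and $|s-x|\le r/4$, and \emph{far} otherwise. By \eqref{eq:z}, the inequality $|z_1|\le3x_1|z_0|$ implies $|z_0|\asymp1$, and its failure implies $|z_0s-z_1|\ge|z_1|/3\ge c$. So the far points form at most two intervals, on which $|z_0s-z_1|\ge cr$. By \eqref{eq:der}, their contribution to the projected density is at most
\begin{equation}\label{eq:far}
 Cr^{-1-|\beta|/2}\int_0^\delta u^{-1/2}du\le C\delta^{1/4}.
\end{equation}

Suppose that there are near points. Then $|z_0|\asymp1$ and $0<x\le3x_1$, and every near $s$ satisfies $s/2\le x\le3s/2$. Write
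\[
 \xi(s,u)\cdot\gamma'(t)=z_0\bigl(D+u+\Delta(s)\bigr),
\]
where $D=y-\phi(x)$ and $\Delta(s)=\phi(x)-\phi(s)-\phi'(s)(x-s)$. For near $s$ we have $\Delta(s)\asymp x^\beta(s-x)^2$ and $\Delta'(s)=\phi''(s)(s-x)$. Hence $\phi''(s)^{1/2}|ds|\asymp\Delta^{-1/2}|d\Delta|$ on each side of $x$. The contribution of the near points to the density at $\tau$ is therefore at most $C\,\Theta(\tau/z_0-D)$, where
\[
 \Theta(b)=\int_{\delta^4}^{\delta}u^{-1/2}(b-u)^{-1/2}\,\mathbf 1_{\{u<b\}}\,du .
\]
We have $\Theta\le\pi$ everywhere, which with \eqref{eq:far} proves (P1).

Moreover $\Theta(b)=0$ for $b\le\delta^4$, and $\Theta(b)\le C\delta^{1/4}$ for $b\ge\delta^{1/2}$. So the density is $O(\delta^{1/4})$ on $|\tau|\le\delta^5$, except for those $t$ with $0\le x(t)\le3x_1$ and $0<|D(t)|\le2\delta^{1/2}$. The set $\{t:z_0\ne0,\ 0\le x\le3x_1\}$ is a finite union of points and compact intervals. On each side of each of its points $t_1$, within the set, $D$ is a convergent power series in a fractional power of $|t-t_1|$. Locally on that side, either $D$ vanishes identically or $|D(t)|\ge c|t-t_1|^C$. By compactness the exceptional set has measure $O(\delta^\alpha)$, which proves (P3).

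Finally let $t\in J_1$ and $x\ge r$. Then $D=0$, and all $s\in[x,x+r/4]$ are near. On this interval $\Delta$ covers $[0,cr^{2+|\beta|}]\supset[0,\delta]$. If $b=\tau/z_0\in[2\delta^4,\delta]$, the density at $\tau$ is thus at least
\[
 c\int_{b/2}^bu^{-1/2}(b-u)^{-1/2}du=c\pi/2 .
\]
So the sum of $m'$, $m''$ and the reflection of $m''$ in the origin has all the required properties.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:curve}]
A nonplanar curve admits a frame by Propositions~\ref{prop:symbol} and~\ref{prop:binormal}. For a planar curve we may take $d=2$, since energies depend only on the component of $\xi$ parallel to the plane and Theorem~\ref{thm:main} involves only energies. If every direction is tangent, then $N=S^1$, and Theorem~\ref{thm:hyper} excludes a frame. Otherwise $v\cdot\gamma'$ has no zero for some $v$. The curve is then a smooth graph over the line $\R v$, and $\{e_{\eta nv}\}_{n\in\Z}$ is a frame for small $\eta>0$ \cite[Theorem 4.1]{Lev}.
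\end{proof}

\section{Scope and a remaining problem}\label{sec:scope}

Theorem~\ref{thm:main} holds for every finite measure, and it shows that the nonexistence of a frame always has a proof of the type given in \cite{FSW}. It is not a decision procedure: for a given measure one must still produce the inequality \eqref{eq:obs} or rule it out. In particular, we make no claim about the conjecture on Bernoulli convolutions in \cite{FSW}.

Some smoothness is necessary in Theorem~\ref{thm:hyper}. Given $0<\alpha<1$, let $\vartheta$ be $\pi$ times the Cantor function of a self-similar Cantor set of dimension $\alpha$ in $[0,1]$, extended by $\vartheta(t+1)=\vartheta(t)+\pi$. The curve with unit tangent $(\cos\vartheta(t),\sin\vartheta(t))$, $0\le t\le2$, is closed, convex and of class $C^{1,\alpha}$. Up to a null set it is a countable union of segments, so it admits a Fourier frame by Theorem~\ref{thm:flat}. We expect, but have not proved, that the threshold is $\alpha=1$.

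\begin{conjecture}
The surface measure of a closed $C^{1,1}$ hypersurface in $\R^d$ admits no Fourier frame.
\end{conjecture}

\end{document}
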